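\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
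\newcommand{\p}{\mathfrak{p}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[$T^1$-minimal models and NCCRs]{$T^1$-minimal models and the existence of noncommutative crepant resolutions in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

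\begin{abstract}
Let $R$ be a complete local Gorenstein canonical 3-fold singularity with a log canonical hyperplane section. We give a necessary and sufficient geometric condition for $R$ to have a noncommutative crepant resolution (=NCCR). Call a crepant partial resolution $T^1$-minimal if it is a complete locally $\QQ$-factorial local complete intersection, with compact singular locus, whose sheaf $T^1$ of first order deformations is nef. We show that $R$ has an NCCR if and only if every $T^1$-minimal model is smooth. Similarly, the derived equivalence between $\QQ$-factorial terminalizations and maximal modification algebras conjectured by Iyama and Wemyss exists if and only if every $T^1$-minimal model is terminal. The main step determines when the singular derived category of a crepant model, now with curves of singularities, has no rigid objects. As an application we find smoothings of cusps that have a crepant resolution by rational surfaces with normal crossings, but have no NCCR.
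\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A Gorenstein 3-fold singularity with a noncommutative crepant resolution (=NCCR) has a crepant resolution, and the two are derived equivalent \cite{VdBNCCR}. In the other direction, Iyama and Wemyss conjectured that every $\QQ$-factorial terminalization of a Gorenstein canonical 3-fold is derived equivalent to a maximal modification algebra (=MMA), and they proved this when the fibres are curves \cite[\S1.5]{IW2}. With two-dimensional fibres it is known for special classes, such as quotient singularities \cite{BKR}, toric singularities \cite{Broomhead} and cones over del Pezzo surfaces \cite{VdBNCCR,Tomonaga}. It is not always true. Dao \cite{Dao} showed that a factorial 3-fold hypersurface singularity has no NCCR, and some of these have crepant resolutions (see \cite[\S2.1]{VdBICM}). So the problem is to decide, from the geometry, which 3-fold singularities have an NCCR and which satisfy the conjecture.

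Throughout, $(R,\m)$ is a 3-dimensional complete local Gorenstein $\CC$-algebra with residue field $\CC$ and canonical singularities. We solve both problems under the hypothesis
\begin{itemize}
\item[(LC)] there is $0\neq t\in\m$ such that $(\Spec R,\dv t)$ is log canonical.
\end{itemize}
This says that $\Spec R$ is a one-parameter deformation of a semi-log canonical (=slc) surface. It holds at every Gorenstein canonical point of the total space of a stable family of surfaces over a curve. In particular it holds for cDV and toric singularities, for cones over del Pezzo surfaces and for smoothings of cusps. It bounds neither the multiplicity of $R$ nor the number of exceptional surfaces.

\subsection{Results on singular derived categories}
A \emph{crepant model} is a projective birational morphism $f\colon X\to\Spec R$ with $X$ normal and Gorenstein and $\omega_X=f^*\omega_R$. A closed subset of $X$ is \emph{compact} if it lies in the closed fibre. Let $T^1_X=\sExt^1(\Omega_X,\O_X)$. We say that $T^1_X$ is \emph{nef} if $\O(1)$ is nef on $\Proj\Sym T^1_X$.

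\begin{defin}
A crepant model $X$ is \emph{$T^1$-minimal} if it is a complete locally $\QQ$-factorial local complete intersection (=lci), $\Sing X$ is compact, and $T^1_X$ is nef.
\end{defin}

Nefness amounts to one inequality for each curve in $\Sing X$. If $X$ is a divisor in a smooth 4-fold, it says that $X\cdot C\geq0$ for these curves $C$.

Let $\overline{\Dsg(X)}$ be the idempotent completion of $\Db(\coh X)/\per(X)$. An object $N$ is \emph{rigid} if $\Hom(N,N[1])=0$. We call $X$ \emph{rigid-free} if $\Sing X$ is compact and $\overline{\Dsg(X)}$ has no non-zero rigid object.

\begin{thm}\label{intro1}(=\ref{rigidfree})
Assume (LC). A crepant model is rigid-free if and only if it is $T^1$-minimal.
\end{thm}

For isolated hypersurface singularities only $\QQ$-factoriality is at issue, and \ref{intro1} reduces to \cite[1.2(4)]{IW2}, which rests on \cite{Dao}. The new phenomenon occurs along curves of singularities, where the existence of a rigid object is decided by the sign of a degree.

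\subsection{Results on MMAs and NCCRs}
The following is our main result.

\begin{thm}\label{intro2}(=\ref{main})
Assume (LC).\\
(1) $R$ has an NCCR if and only if every $T^1$-minimal model is smooth.\\
(2) Some $\QQ$-factorial terminalization of $\Spec R$ is derived equivalent to an MMA if and only if every $T^1$-minimal model is terminal.\\
(3) In all cases $R$ has MMAs. They are derived equivalent to a $T^1$-minimal model which has the least number of compact divisors among all such models.\\
(4) If $T$ is a tilting bundle on a crepant model $X$, then $\End_X(T)$ is an MMA if and only if $X$ is $T^1$-minimal.
\end{thm}

Thus the noncommutative minimal model program need not reach a terminalization, and $T^1$ says where it stops. The passage from \ref{intro1} to \ref{intro2} uses two tools, neither of which needs (LC). The first (\ref{blowup}) puts a tilting bundle on the blow-up of a modifying module. It adapts the constructions of Artin--Verdier \cite{AV} and Bongartz \cite{Bongartz}. The second (\ref{extension}) extends any modifying generator to a vector bundle without higher self-extensions on any rigid-free model. Its proof uses elementary modifications in the manner of Langton \cite{Langton} and Chen--Sun \cite{CS}.

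\subsection{Application to cusp singularities}
One might hope that an NCCR exists whenever there is a crepant resolution whose exceptional surfaces are smooth, rational and cross normally. Quiver descriptions of 3-folds of this kind are sought in \cite[\S1.3]{AAB}. The criterion shows that they do not always exist.

\begin{thm}\label{intro3}(=\ref{cusp}, \ref{example})
Let $R$ be the total space of a smoothing of a cusp, with parameter $t$, which has a semistable projective crepant resolution. For every $a\geq2$ the ring $R[t^{1/a}]$ also has such a resolution, but has no NCCR. For instance
\[
\CC[[x,y,z,t]]/(xyz+x^4+y^4+z^4-t^8)
\]
has no NCCR, although it has a projective crepant resolution whose exceptional divisors are smooth rational surfaces with normal crossings.
\end{thm}

\subsection{Conjectures}
We use (LC) only through \ref{lc}, in \S\ref{lcisection}--\S\ref{nefsection}. We have not been able to remove it. The main difficulty is that curves of singularities can then have more complicated local types.

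\begin{conj}
Theorem \ref{intro1}, and hence Theorem \ref{intro2}, holds without (LC).
\end{conj}

\medskip\noindent
{\bf Conventions.} CM means maximal Cohen--Macaulay, $(-)^\vee=\sHom(-,\O)$, and $h^i$ is the length of $H^i$ over $R$. Differentials are continuous. We fix a generator $\Omega$ of $\omega_R$, which trivializes $\omega_X$ on every crepant model. If the support of a coherent sheaf meets the closed fibre in dimension at most $i$, then its cohomology vanishes above degree $i$; we use this without comment. Over $R$, Grauert--Riemenschneider vanishing holds by \cite{Murayama}. By \cite[22.1]{LM}, every set of crepant divisors over $\Spec R$ is the set of exceptional divisors of a $\QQ$-factorial crepant model. There are only finitely many crepant divisors.

\section{Preliminaries}

\subsection{Modifying modules and stable Ext sheaves}
A reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is CM. Then $\Ext^1_R(M,M)$ has no non-zero finite length submodule, and the converse holds if $M$ is CM \cite[2.7]{IW2}. We call $M$ a \emph{generator} if $R$ is a summand. If $\add M$ is maximal among modifying modules, $\End_R(M)$ is an \emph{MMA}. An \emph{NCCR} is an algebra $\End_R(M)$ of finite global dimension with $M\neq0$ modifying. NCCRs are MMAs, and all MMAs of $R$ are derived equivalent \cite[\S4]{IW1}.

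Let $X$ be a crepant model. Call $N\in\overline{\Dsg(X)}$ \emph{modifying} if $\Hom(N,N[1])$ has no non-zero finite length submodule.

\begin{prop}[{\cite[\S2.2, \S4.2]{IW2}}]\label{IW}
Let $T$ be a tilting bundle on $X$. Then $H^0(T)$ is modifying with endomorphism ring $\End_X(T)$, and $\Dsg(X)$ is idempotent complete. The ring $\End_X(T)$ is an MMA if and only if $\Dsg(X)$ has no non-zero modifying object.
\end{prop}

For $M,N\in\overline{\Dsg(X)}$ let $\E^i(M,N)$ be the sheaf of local morphisms $M\to N[i]$. It is coherent and supported on $\Sing X$, which has dimension at most one. Objects of $\Dsg(X)$ are represented by CM sheaves, for which morphisms of large degree are Ext groups. So the local-to-global spectral sequence gives
\begin{equation}\label{ltg}
0\to H^1(\E^{i-1}(M,N))\to\Hom(M,N[i])\to H^0(\E^i(M,N))\to0.
\end{equation}

\begin{lemma}\label{duality}
Suppose that $\Sing X$ is compact, and write $\E^i=\E^i(N,N)$. If $\E^1$ has no non-zero finite length subsheaf, then $\E^1\cong\sExt^2(\E^0,\O_X)$ as $\E^0$-bimodules, and $N$ is rigid if and only if $H^1(\E^0)=0$. Here $N$ is a CM sheaf, or is locally a summand of a CM sheaf with the same property.
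\end{lemma}
\begin{proof}
The isomorphism will be functorial, so let $N$ be a CM sheaf. Then $\sEnd N$ is CM, and $\E^0=\sEnd N/J$ where $J$ is the image of $N^\vee\otimes N$. The cone of $N^\vee\Lo N\to J$ lies in negative degrees and is supported in codimension two. Hence
\[
\sExt^2(\E^0,\O)=\sExt^1(J,\O)=\sExt^1(N^\vee\Lo N,\O)=\E^1.
\]
By Serre duality $H^0(\E^1)$ is dual to $H^1(\E^0)$. Now use \eqref{ltg}.
\end{proof}

\begin{lemma}\label{reglue}
Let $N$ be supported on an irreducible compact curve, and put $\A=\E^0(N,N)$. For each coherent locally projective $\A$-module $\cP$ there is $N'\in\overline{\Dsg(X)}$, locally in $\add N$, with $\E^0(N',N')=\sEnd_\A\cP$.
\end{lemma}
\begin{proof}
Let $U_1,U_2\subset X$ be the complements of two different points of the curve. Over $U_1$, $U_2$ and $U_1\cap U_2$ the curve is affine, so there $\add N$ is equivalent to the category of projective $\A$-modules. Thus $\cP$ gives objects on $U_1$ and $U_2$ and an isomorphism on the overlap. Such data glue in the idempotent completion \cite{BF}.
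\end{proof}

\subsection{Complete intersections}\label{ci}
Suppose that $X$ is lci, and let $p\colon P=\Proj\Sym T^1_X\to X$. The cohomology operators make $\bigoplus_n\sExt^{2n+i}(M,N)$ a finitely generated graded $\Sym T^1_X$-module. Let $\F^i(M,N)$ be the associated coherent sheaf on $P$. This is a cohomological bifunctor on $\overline{\Dsg(X)}$, and $\F^{i+2}=\F^i(1)$.

Locally $X$ is cut out by a regular sequence $g_1,\dots,g_c$ in a regular affine scheme $W$. Put
\[
\widetilde X=\Big\{F:=\sum\sigma_ig_i=0\Big\}\subset W\times\PP^{c-1}.
\]
The singular locus of $\widetilde X$ is $P$, and a change of generators $g_i$ acts by a projective bundle automorphism preserving $F$. By a theorem of Orlov, in the form given in \cite[\S2--3]{BW}, there is an equivalence $\Dsg(\widetilde X)\simeq\Dsg(X)$ over this chart. It is induced by a functor of bounded derived categories, it identifies $\F^i$ with the stable Ext sheaves on $\widetilde X$, and there is a spectral sequence $R^ap_*\F^b\Rightarrow\E^{a+b}$. Consequently, if $\dim P\leq1$,
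\begin{equation}\label{EF}
\text{the natural map }\E^i\to p_*\F^i\text{ is onto, with kernel locally isomorphic to }R^1p_*\F^{i-1}.
\end{equation}

\subsection{Log canonical sections}
Assume (LC) and fix $t$. On any crepant model $X$ the pair $(X,\dv t)$ is log canonical, so $S=\dv t$ is a Gorenstein slc surface with $\omega_S\cong\O_S$. Its singular points are Du Val points, normal crossings, pinch points, simple elliptic points, cusps or degenerate cusps \cite[4.21]{KSB}. We need two consequences of this classification (see \cite{SB,Stevens}). At a point of embedding dimension $k\geq4$ the multiplicity is $k$ and the projectivized tangent cone is a reduced nodal curve. The double curve is smooth except at degenerate cusps, where it is a union of coordinate axes.

\begin{lemma}\label{lc}
Assume (LC), and let $X$ be a crepant model.\\
(1) Let $x\in X$ have embedding dimension $k+1\geq5$. Then $t\notin\m_x^2$. The projectivized tangent cone $E\subset\PP^k$ is a reduced Gorenstein surface of degree $k$ with $\omega_E=\O_E(-1)$ and $\chi(\O_E)=1$, and $E\cap\{t=0\}$ is a nodal curve. The blow-up of $x$ is a crepant model.\\
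(2) $X$ is lci if and only if all its points have embedding dimension at most five. In this case $\dim P\leq1$, and at the generic point of each curve in $P$ the hypersurface $\widetilde X$ has an even-dimensional simple singularity.\\
(3) Let $C\subset\Sing X$ be an irreducible compact curve. Then $S$ has double normal crossings at the generic point of $C$, and $C$ is at worst nodal.
\end{lemma}
\begin{proof}
(1) Being Gorenstein, $X$ has multiplicity at least $k$ at $x$. If $t\in\m_x^2$, then $S$ would have multiplicity $k+1\geq2k$, which is absurd. So $t\notin\m_x^2$, both $S$ and $X$ have multiplicity $k$, and $t$ is part of a minimal reduction of $\m_x$. By \cite{Sally} the associated graded ring is Gorenstein with $h$-vector $(1,k-2,1)$, and so $t$ is regular on it. This gives the claims on $E$. The blow-up has $E$ as a reduced Gorenstein Cartier divisor, so it is normal and Gorenstein. Its canonical bundle is trivial on $E$ by adjunction, so it is crepant.

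(2) Gorenstein rings of codimension at most two are lci, while an lci of codimension $k-2\geq3$ has multiplicity at least $2^{k-2}>k$. At the generic points of singular curves $X$ has Du Val singularities. The remaining curves of $P$ are the fibres $\PP^1$ over the finitely many points with $k=4$. There the nodal quartic curve in (1) is the base locus of a pencil of quadrics in $\PP^3$. At most one member is singular at any base point, so the general member is smooth by Bertini's theorem. Hence at the generic point of the fibre $\widetilde X$ is a 4-dimensional isolated singularity of corank at most one.

(3) The surface $S$ is singular along $C$, which gives the first claim. Let $C'$ be the normalization of a curve over $C$ in the normalization of $S$. By adjunction $K_{C'}+\mathrm{Diff}\equiv0$, and the different has coefficient one at each point over a degenerate cusp. So $C$ has at most two branches through degenerate cusps in total.
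\end{proof}

\section{Rigid objects and $T^1$-minimal models}

In this section $X$ is a crepant model. We construct a modifying object whenever one of the conditions for $T^1$-minimality fails, and then show that there are none otherwise.

\subsection{$\QQ$-factoriality and compactness}

\begin{prop}\label{Qfact}
$\overline{\Dsg(X)}$ has no non-zero modifying object if and only if $X$ is rigid-free. In this case $X$ is complete locally $\QQ$-factorial.
\end{prop}
\begin{proof}
If $\Sing X$ is compact, modifying and rigid mean the same by \eqref{ltg}. Let $O=\widehat\O_{X,x}$. If $O$ is not $\QQ$-factorial, put $B=\{x\}$ and let $\pi$ be a small $\QQ$-factorialization of $\Spec O$. If $x$ lies on a non-compact curve $B\subset\Sing X$, take instead a crepant model $\pi$ of $O$ with a single exceptional divisor, lying over $B$.

In both cases the fibres of $\pi$ have dimension at most one. By \cite[\S3.2]{VdB1d} there is a tilting bundle $\O\oplus\N$ with $\N$ globally generated and $\det\N$ ample. So $\pi_*\N$ is a non-free modifying CM $O$-module, free away from $B$. Since $B$ is finite over $R$, its formal neighbourhoods in $X$ and $\Spec O$ agree. Thus $\pi_*\N$, being stably a summand of a complex supported on $B$, defines a non-zero modifying object of $\overline{\Dsg(X)}$ (compare \cite{Orlov}).
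\end{proof}

\subsection{Points of large embedding dimension}\label{lcisection}
The next argument is a local form of Severi's theorem on projections of surfaces to $\PP^4$.

\begin{prop}\label{nonlci}
Assume (LC). If $X$ is not lci, then $\Dsg(X)$ has a non-zero rigid object.
\end{prop}
\begin{proof}
Let $x$ have embedding dimension $k+1\geq6$, and let $E$ be as in \ref{lc}(1). We claim that $E$ has either two smooth points with disjoint tangent planes, or a point of embedding dimension at least five. Suppose not. By Terracini's lemma the secant variety of $E$ has dimension at most four. Off the hyperplane $t=0$, the surface $E$ is the divisor of $t$ on the blow-up, so it is slc and has embedding dimension three at general points of its singular curves. Hence the union of all embedded tangent spaces also has dimension at most four. A general projection therefore embeds $E$ in $\PP^4$, necessarily as an lci. Its normal bundle has $c_1=4H$ and $c_2=k^2$, so Riemann--Roch gives $\chi(\O_E)=k(7-k)/12$. This is not $1$ for $k\geq5$, which proves the claim.

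Embed the germ at $x$ using coordinates $(z,t)$, $z=(z_1,\dots,z_n)$. A point of $E$ of embedding dimension at least five lies off the nodal curve $t=0$, so in the chart $z=tz'$ of the blow-up. By \ref{lc}(1) the blow-up has embedding dimension at least six there, and we repeat the argument at that point. Each step extracts a new crepant divisor, so the process stops. We obtain a chart $z=\varphi(t)+t^wz'$ of a crepant model $X'$, and smooth points $y_1,y_2$ of the surface $\{t=0\}\subset X'$, such that
\begin{equation}\label{independent}
T_{y_1},\ T_{y_2}\text{ and }y_1-y_2\text{ span a 5-dimensional subspace of }\CC^n.
\end{equation}
Choose sections $z'=y_i(t)$ of $X'\to\Spec\CC[[t]]$ through the $y_i$. Let $T_i\cong\CC[[t]]^2$ be the relative tangent space along the $i$-th section. Let $\Gamma\subset X$ be the union of the two images, with ideal $I$. It is a plane curve germ, with
\[
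\O_\Gamma=\{(a_1,a_2)\in\CC[[t]]^2\mid a_1\equiv a_2\bmod t^w\},
\]
and it meets $\Sing X$ only at $x$. The sheaf $G=\O_\Gamma$ is not perfect, since otherwise the Gorenstein codimension two ideal $I$ would have two generators and $x$ would have embedding dimension at most four. We show that $G$ is rigid.

Stable cohomology is the cohomology of the cone of $\RHom(G,\O)\Lo G\to\RHom(G,G)$, and $\RHom(G,\O)=\omega_\Gamma[-2]$. This gives an exact sequence
\[
I/I^2\otimes\omega_\Gamma\xrightarrow{\ \nu\ }L:=\Hom(I,\O_\Gamma)\to\Hom_{\Dsg}(G,G[1])\to\omega_\Gamma.
\]
The last map is zero because its source has finite length. Modulo torsion, the source of $\nu$ is the $\CC[[t]]$-dual of the lattice $L\subset(T_1\oplus T_2)[t^{-1}]$. Generically $\nu$ is the identification given by the symplectic form $\Omega/dt$. So the image of $\nu$ is the symplectic dual lattice $L^\#$.

Let $(\delta_1,\delta_2)\in L$, written in the coordinates $z'$. Let $\lambda$ be a linear form over $\CC[[t]]$ killing $y_1(t)-y_2(t)$. Then $t^w\lambda(z'-y_1(t))$ belongs to $I$, and therefore $\lambda(\delta_1-\delta_2)\in\CC[[t]]$. By \eqref{independent} it follows that $\delta_i\in T_i$. Thus $L\subset T_1\oplus T_2$. The latter lattice is self-dual because $X'$ is crepant. Hence $L\subset L^\#$, and $\nu$ is onto.
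\end{proof}

\subsection{Negative curves}
We begin with a statement about quadratic forms.

\begin{lemma}\label{clifford}
Let $\cL$ be a line bundle of negative degree on $\PP^1$. Let $\B=\bigoplus\B^i$ be a graded $\O_{\PP^1}$-algebra with $\B^{i+2}=\B^i\otimes\cL$. Suppose that $\B$ is locally the Clifford algebra of a generically non-degenerate $\cL$-valued quadratic form of rank at least two, and let $d$ be the sum of the orders of the local discriminants.\\
(1) If the rank is odd and $d\leq3$, there is a non-zero locally projective $\B^0$-module $\cP$ with $H^1(\sEnd\cP)=0$.\\
(2) If the rank is even and $d\in\{0,2\}$, there is such a $\cP$ for which also $H^0(\M)=0$, where $\M=\cP\otimes_{\B^0}\B^1\otimes_{\B^0}\sHom_{\B^0}(\cP,\B^0)$.
\end{lemma}
\begin{proof}
Let $K$ be the function field. By Tsen's theorem $\B^0_K$ is a matrix algebra over its centre. We specify $\cP$ by its generic fibre and by lattices over the completed local rings $O=\CC[[s]]$. Locally the form is diagonal with entries powers of $s$. Removing two unit entries replaces $\B$ by $e\B e$ for an idempotent $e\in\B^0$.

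(1) We reduce locally to $\langle s^a,s^b,s^c\rangle$ with $a\leq b\leq c$. Let $\cP_K$ be the sum of two copies of the simple module. If $b=0$, the even Clifford algebra has an idempotent with corner $O$, so there is a projective lattice with endomorphism ring $M_2(O)$. There is at most one point with $b\geq1$. There $(a,b,c)$ is $(0,1,1)$, $(1,1,1)$ or $(0,1,2)$, and the even Clifford algebra $A$ of the ternary form is respectively
\[
O+Oe_{12}+sM_2(O),\qquad O+sM_2(O),\qquad O\langle e_{12}+se_{21},\,s(e_{11}-e_{22})\rangle .
\]
In each case $A+M_2(\CC)=M_2(O)$. Moving each local lattice by an element of $\mathrm{GL}_2(\CC((s)))$, we arrange that $\sEnd\cP\subset M_2(\O_{\PP^1})$ is $A$ at this point and is everything elsewhere. Then the constant matrices map onto the quotient, so $H^1(\sEnd\cP)=0$.

(2) Let $K'$ be the centre of $\B^0_K$. If $d=0$ then $\B^0$ is a product of two Azumaya algebras, interchanged by $\B^1$. A generically simple $\cP$ has $\sEnd\cP=\O$ and $\M=0$.

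If $d=2$, reduce locally to a binary form and take the lattices $e\B^0$. Then $\sEnd\cP$ is a quadratic algebra with discriminant of degree two, so it is $\O\oplus\O(-1)$. The bundle $\M$ has rank two, and squaring is an $\cL$-valued form on it with discriminant of degree two. So $\deg\M=\deg\cL-1\leq-2$, and every global section of $\M$ is isotropic. If $K'$ is a field, the form is anisotropic and we are done. Otherwise there are two isotropic subbundles $\M_\pm$, and their degrees add up to at most $-2$. Multiplying $\cP$ by $(s,1)\in K'$ at a general point changes these degrees by $1$ and $-1$. So we can make both negative.
\end{proof}

\begin{prop}\label{negative}
Assume (LC), and that $X$ is lci with compact singular locus. If $T^1_X$ is not nef, then $\overline{\Dsg(X)}$ has a non-zero rigid object.
\end{prop}
\begin{proof}
Let $C\subset P$ be an irreducible curve on which $\cL=\O(1)|_C$ has negative degree. It is not a fibre of $p$, so it maps birationally to a curve in $\Sing X$. By \ref{lc}(3) it is at worst nodal. We use the charts $\widetilde X=\{F=0\}$ of \S\ref{ci}, with $W$ chosen so that $t$ is a coordinate.

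\emph{Step 1: two invariants.} Complete locally the ideal of $C$ is generated by a regular sequence $(\eta,t)$, where $\eta=(\eta_1,\dots,\eta_{2c})$, and $F\in(\eta,t)^2$. The quadratic part of $F|_{t=0}$ is an $\cL$-valued form $q_0(\eta)$ on the normal bundle of $C$ in $\{t=0\}\subset W\times\PP^{c-1}$. At the generic point we may take $g_2,\dots,g_c$ to be coordinates, so $q_0$ is generically non-degenerate by \ref{lc}(3). The canonical bundle of the ambient space, twisted by $\O(c)$, restricts to the trivial bundle $\omega_X$. By adjunction, $\det q_0$ is therefore a global section of $\omega_C^{-2}$. So either $C\cong\PP^1$ and $\det q_0$ has four zeros, or $p_a(C)=1$ and $q_0$ is everywhere non-degenerate.

At the generic point, completing the square gives $F\equiv\kappa t^h$ modulo $(\eta)^2+(t^{h+1})$ for suitable $\eta$, where the transversal type is $A_{h-1}$. The coefficient $\kappa$ is a well-defined non-zero rational section of $\cL$. Since $\deg\cL<0$, it has a pole.

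\emph{Step 2: completing the square at a closed point $y\in C$.} Suppose that $F=Q+t^jG$ with $Q\in(\eta)^2$ and $1\leq j<h$. This holds for $j=1$. The function $G$ vanishes on $C$, since $F$ is singular along $C$ and $j<h$. Let $b(\eta)$ be its linear part in $\eta$. If $b=2q_0(v,-)$ with $v$ regular at $y$, then replacing $\eta$ by $\eta+t^jv$ increases $j$. Let $j_y\leq h$ be the value at which this stops. If $j_y=h$, as happens when $q_0$ is non-degenerate at $y$, then $\kappa$ is regular at $y$. Hence $C\cong\PP^1$.

Let $s$ be a coordinate on $C$ at $y$, and use the final $\eta$. Over $\CC((s))$ the equations $\partial F/\partial\eta=0$ have a unique solution $\eta=\gamma(t)=\sum_{j\geq j_y}\gamma_jt^j$, and $\gamma_{j_y}$ has a pole if $j_y<h$. Taylor expansion about this critical point gives
\begin{equation}\label{taylor}
F|_{\eta=0}\equiv F|_{\eta=\gamma}=\kappa t^h+\cdots\pmod{t^{2j_y}}.
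\end{equation}
So $\kappa$ is regular at $y$ whenever $2j_y>h$. Therefore $m:=\min_yj_y$ satisfies $2m\leq h$.

Put $J=(\eta,t^m)$. By \eqref{taylor} we have $F\in J^2$. The ideal $J$ is the $C$-primary component of $(t^m)+\mathrm{Jac}(F)$, so it is independent of the choices. Writing $u=t^m$, the quadratic form defined by $F$ on the dual of $J/J^2\otimes\O_C$ is
\[
q(\eta,u)=q_0(\eta-\gamma_mu)+\kappa'u^2,\qquad
\kappa'=\begin{cases}\kappa&\text{if }2m=h,\\0&\text{if }2m<h.\end{cases}
\]
If $2m=h$, then $q$ has odd rank and its discriminant has degree $4+\deg\cL\leq3$. If $2m<h$, then $q$ has a radical of rank one. The quotient form $q'$ is $q_0$ on the lattice $\O_C^{2c}+\O_C\gamma_m$. As $\gamma_m$ has a pole somewhere, the discriminant of $q'$ has degree $0$ or $2$.

\emph{Step 3: the rigid object.} Cover $p(C)$ by two charts. The images of the sheaves $\O/J$ under Orlov's functor agree on the overlap, so they glue to $N\in\Db(\coh X)$ supported on $p(C)$. As $J$ is generated by a regular sequence and $F\in J^2$, the algebra $\A=\bigoplus\F^i(N,N)$ is locally the Clifford algebra of $F\in J^2/J^3$ over $\O/J$. (This is the cohomology of the endomorphism complex of the Koszul matrix factorization.) In particular $\A$ is flat over $\CC[t]/t^m$ and has no finite length subsheaves. Since $p|_C$ is finite, $\E^i(N,N)=p_*\A^i$. The algebra $\B=\A/t\A$ is locally the Clifford algebra of $q$.

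It is enough to find a non-zero locally projective $\B^0$-module $\cP$ with $H^1(\sEnd\cP)=0$. Indeed, on a curve such modules lift along nilpotent ideals, by lifting over two affine charts. The endomorphism sheaf of a lift to $\A^0$ is filtered by copies of $\sEnd\cP$. Then \ref{reglue} and \ref{duality} give a rigid object.

If $2m=h$, apply \ref{clifford}(1). If $2m<h$, the radical generates a square zero ideal $\mathfrak n\subset\B$, and $\B'=\B/\mathfrak n$ is locally the Clifford algebra of $q'$. By \ref{duality} and flatness, $\B^1\cong\sHom(\B^0,\omega_C)$ as bimodules. So there is a map $\tau\colon\B^1\to\omega_C$ for which $\tau(ab)$ is a perfect pairing. It vanishes on $\mathfrak n^0\times\mathfrak n^1$, and comparing ranks gives $\mathfrak n^0\cong\sHom(\B'^1,\omega_C)$. Take $\cP'$ and $\M$ from \ref{clifford}(2) for $\B'$, and lift $\cP'$ to a $\B^0$-module $\cP$. Then
\[
0\to\sHom(\M,\omega_C)\to\sEnd\cP\to\sEnd\cP'\to0
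\]
is exact, and $H^1$ vanishes on both ends.
\end{proof}

\subsection{The nef case}\label{nefsection}
The following uses a global version of Hochster's theta invariant, which is the tool used in \cite{Dao} for isolated hypersurfaces. It is no longer additive, and nefness controls the sign of the error.

\begin{prop}\label{nef}
Assume (LC). If $X$ is $T^1$-minimal, then it is rigid-free.
\end{prop}
\begin{proof}
Suppose that $N\neq0$ is rigid. By \ref{lc}(2), $P$ is projective over $\CC$ of dimension at most one. For $M\in\overline{\Dsg(X)}$ put
\[
\Theta(M)=\chi(\F^0(N,M))-\chi(\F^1(N,M)).
\]
For $M=N$, \eqref{ltg} gives $H^1(\E^0)=0=H^0(\E^1)$. By \eqref{EF} we get $R^1p_*\F^0=0$, and then $H^1(\F^0)=0=H^0(\F^1)$. The identity is a non-zero section of $\F^0$. Hence $\Theta(N)>0$, and we will contradict this.

\emph{Step 1: triangles.} A triangle $M'\to M\to M''$ gives an exact sequence
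\[
0\to\mathcal K\to\F^0(N,M')\to\F^0(N,M)\to\cdots\to\F^1(N,M'')\to\mathcal K(1)\to0.
\]
Since $\O(1)$ is nef,
\begin{equation}\label{super}
\Theta(M)-\Theta(M')-\Theta(M'')=\chi(\mathcal K(1))-\chi(\mathcal K)\geq0.
\end{equation}
Equality holds if $M''$ has finite support in $P$.

\emph{Step 2: if $M$ has finite support in $P$, then $\Theta(M)=0$.} We may assume that the support is one point, over $x\in X$, and work with CM modules over $O=\widehat\O_{X,x}$. A cohomology operator not vanishing at this point gives $M\cong M[2]$. So $M$ has a 2-periodic complete resolution $\mathbb F$ by free modules of equal rank, which is split exact on the punctured spectrum. For a finitely generated module $L$, let $e(L)$ be the difference of the lengths of the two homology groups of $L\otimes\mathbb F$. Then $\Theta(M)=\pm e(N^\vee)$, and $e$ is additive on exact sequences.

Clearly $e(O)=0=e(\CC)$. The determinant of the exact periodic complex $\mathbb F$ on the punctured spectrum is an invertible function, so it is a unit of $O$. If $L$ is the normalization of a curve, then $e(L)$ is up to sign the valuation of this unit, which is zero. So $e$ vanishes in dimension at most one. If $\p$ has height one, then by $\QQ$-factoriality a multiple of $[O/\p]$ equals some $[O/gO]=0$ modulo modules of dimension at most one. Thus $e=0$.

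\emph{Step 3: generic stalks.} Let $\xi$ run through the generic points of the curves in $P$, and let $M_\xi$ be the image of $M$ in the idempotent completion of $\Dsg(\O_{\widetilde X,\xi})$. Choose a line bundle $H$ on $X$ such that $p^*H(1)$ is ample, and put $M\langle n\rangle=M\otimes H^n[2n]$. Any collection of morphisms $M_\xi\to M'_\xi[i]$ extends, up to units, to a section of $\F^i(M,M'\langle n\rangle)$ for suitable $n\gg0$. By \eqref{EF} and \eqref{ltg} this section lifts to a morphism. Applying Steps 1 and 2 to generic isomorphisms, we see that $\Theta(M)$ depends only on the objects $M_\xi$.

By \ref{lc}(2) each generic category is that of an even-dimensional simple singularity. So it has finitely many indecomposables. It is 2-periodic and Calabi--Yau of odd dimension, so each indecomposable has a non-split self-extension. Let $G_\xi$ be the sum of the indecomposables, and put $\delta(M)=\sum_\xi\operatorname{length}\Hom(G_\xi,M_\xi)$. Both $\Theta$ and $\delta$ are linear in the multiplicities of the indecomposables, so $\Theta\leq B\delta$ for a constant $B$. The middle term of a non-split self-extension has $\delta$ strictly less than that of the split one. Hence there is $\varepsilon>0$ such that every $M$ lies in a triangle $M\langle n\rangle\to M_1\to M$ with $\delta(M_1)\leq(2-\varepsilon)\delta(M)$. By \eqref{super}, $\Theta(M_1)\geq2\Theta(M)$. Iterating from $N$ gives
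\[
2^j\Theta(N)\leq B(2-\varepsilon)^j\delta(N)\qquad\text{for all }j,
\]
so $\Theta(N)\leq0$.
\end{proof}

Combining \ref{Qfact}, \ref{nonlci}, \ref{negative} and \ref{nef} gives the main result of this section.

\begin{thm}\label{rigidfree}
Assume (LC). A crepant model is rigid-free if and only if it is $T^1$-minimal.
\end{thm}

\section{MMAs and NCCRs via rigid-free models}

We do not assume (LC) until \ref{main}.

\subsection{Blowing up a modifying module}
In the next two lemmas $W\to\Spec R$ is projective and birational, and $\N$ is a globally generated bundle of rank $r$ on $W$ with ample determinant.

\begin{lemma}\label{count}
Let $i\geq1$, and let $\G$ be a coherent sheaf whose support meets the closed fibre in dimension at most $i$. If $0<h^i(\G)<\infty$, then
\[
h^i(\G\otimes\N)<r\,h^i(\G)<h^i(\G\otimes\N^\vee).
\]
The weak inequalities hold without ampleness, and also if $h^i(\G)=0$.
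\end{lemma}
\begin{proof}
Choose sections $s_1,\dots,s_r$ of $\N$ such that the open set $U$ on which they are a basis meets every $i$-dimensional component of the closed fibre of $\Supp\G$. The maps $\G^r\to\G\otimes\N$ and $\G\otimes\N^\vee\to\G^r$ are then surjective on $H^i$. This gives the weak inequalities.

For $s\in H^0(\N)$ write $s=\sum\varphi_j(s)s_j$ on $U$. Let $A$ be the $R$-algebra generated by all the $\varphi_j(s)$. By ampleness the map to the Grassmannian is finite, so $U\to\Spec A$ is finite. On sheaves supported in $\Supp\G$, the Matlis dual of $H^i$ is left exact, so it is $\Hom(-,\I)$ for a quasi-coherent sheaf $\I$. Put $V=\Hom(\G,\I)$. The image of any non-zero $b\in V$ has compact support and non-zero $H^i$, so its support meets $U$ in dimension $i$. In particular $V$ embeds in $\Hom_U(\G,\I)$.

If the first inequality is an equality, every $r$-tuple in $V$ extends from $\G^r$ to $\G\otimes\N$. If the second is an equality, every $b\otimes s$ has the form $\sum b_j\otimes s_j$ with $b_j\in V$. Either way $V$ is stable under all $\varphi_j(s)$. Being finite-dimensional, it is killed by an ideal of finite codimension in $A$. So the image of $b$ has finite support on $U$, a contradiction.
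\end{proof}

\begin{lemma}\label{euler}
Suppose that $\O$ is a summand of $\N$, and that $\G\neq0$ is coherent with $\RG(\G\otimes\N^\vee)=0$. Then $\Supp\G$ is compact of dimension two, and $\RG(\G\otimes\sEnd\N)\neq0$.
\end{lemma}
\begin{proof}
Localize at a generic point of the image of $\Supp\G$ in $\Spec R$. We have $\chi(\G)=\chi(\G\otimes\N^\vee)=0$, which by ampleness is impossible if the support has dimension at most one. This proves the first claim. The second follows from $\chi(\G\otimes(\N-r)\otimes(\N^\vee-r))=-c_1(\N)^2\cdot[\G]\neq0$.
\end{proof}

Let $M$ be a modifying generator of rank $r$, and $\Lambda=\End_R(M)$. Note that $M$ is CM. Let $X_M$ be the normalized blow-up of $M$, that is, the normalization of the closure of the graph of the rational map from $\Spec R$ to the Grassmannian of rank $r$ quotients of $M$. The pullback of $M$ modulo torsion is a bundle $\N$ as above.

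\begin{thm}\label{blowup}
$X_M$ is a crepant model, and $\N$ is a summand of a tilting bundle on it.
\end{thm}
\begin{proof}
Write $W=X_M$. Let $g\colon Z\to W$ be a projective resolution, $N=g^*\N$, and $\omega=\omega_Z\supset\O_Z$. Let $L$ denote either of $\O_Z$ and $\omega$, and $L'$ the other. Then $H^{>0}(L)=0$, and by reflexivity $H^0(N\otimes L)=M$ and $H^0(\sEnd N\otimes L)=\Lambda$. Global generation gives $H^2(N\otimes L)=0$.

\emph{Step 1: a dimension count.} Over a non-maximal prime the fibres have dimension at most one, so there $H^1(N\otimes L)=0$. Duality gives $H^1(N^\vee\otimes L)=0$ there, and then so does $H^1(\sEnd N\otimes L)$ vanish, by global generation. Thus all the higher cohomology has finite length. Since $M$ and $\Lambda$ are CM, Grothendieck duality gives
\begin{equation}\label{GD}
h^2(N^\vee\otimes L)=h^1(N\otimes L')=:c_L,\qquad h^2(\sEnd N\otimes L)=h^1(\sEnd N\otimes L').
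\end{equation}
Choose $r$ sections of $\N$ which form a basis at some point of each component of the closed fibre of $Z$. They give an exact sequence $0\to N^\vee\to\O^r\to\cC\to0$, pulled back from $W$, in which $\Supp\cC$ meets the closed fibre in dimension at most one. It shows that $h^1(\cC\otimes L)=c_L$. Tensoring with $N\otimes L$ gives the exact sequence
\[
H^1(\sEnd N\otimes L)\to H^1(N\otimes L)^r\to H^1(\cC\otimes N\otimes L)\to H^2(\sEnd N\otimes L)\to0.
\]
Summing over both $L$ and using \eqref{GD}, we get $\sum_Lh^1(\cC\otimes N\otimes L)\geq r\sum_Lc_L$. By the weak inequality in \ref{count},
\begin{equation}\label{equal}
h^1(\cC\otimes L\otimes N)=r\,h^1(\cC\otimes L)\qquad\text{for both }L.
\end{equation}
For $L=\omega$ both sides can be computed on $W$, by Grauert--Riemenschneider vanishing. So \ref{count} gives $c_\omega=0$, that is $H^1(N)=0$.

\emph{Step 2: crepancy.} The sheaf $\cR=R^1g_*\O_Z$ has compact support of dimension at most one. As $\O_Z$ and $N$ have no higher cohomology, the Leray spectral sequence gives $R^2g_*\O_Z=0$, $H^1(\cR)=0$, $h^2(\O_W)=h^0(\cR)$ and $h^2(\N)=h^0(\cR\otimes\N)$. Thus
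\[
h^2(\N)\geq\chi(\cR\otimes\N)=r\,h^2(\O_W)+c_1(\N)\cdot[\cR].
\]
By \ref{count} this forces $h^2(\O_W)=0=h^2(\N)$, and then $\cR=0$. So $W$ has rational singularities. Now \eqref{equal} for $L=\O$ can also be computed on $W$, and $c_\O=0$. Global generation gives $H^2(\sEnd N\otimes L)=0$, and \eqref{GD} gives
\[
\RG(\sEnd\N)=\Lambda=\RG(\sEnd\N\otimes\omega_W).
\]
By \ref{euler} applied to $\omega_W/\O_W$, the model $W$ is Gorenstein and crepant.

\emph{Step 3: completion to a tilting bundle.} On each compact divisor of $W$ choose a point $y$ at which $W$ is smooth, and a smooth formal arc through $y$ not contained in the closed fibre. These arcs are finite over $R$, so closed in $W$. Let $G$ be the sum of their structure sheaves. Choose exact sequences
\[
0\to I\to\N_0\to G\to0,\qquad 0\to\V\to\N_1\to I\to Q\to0,
\]
with $\N_0\to G$ and $\N_1\to I$ right $\add\N$-approximations. Then $\Ext^{>0}(\N,I)=0$. We claim that $Q=0$.

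The sheaf $Q$ is the kernel of $\N\otimes_\Lambda\Hom(\N,G)\to G$. So at a closed point $z$ of its support there is a non-zero $\Lambda$-linear map of fibres $\N|_z\to\N|_y$, for one of the chosen $y$. Both fibres are quotients of $M=\Lambda e$, where $e$ is the idempotent of a summand $R$, and both have one-dimensional $e$-part. Hence they are the same quotient of $M$. Only finitely many $z$ have this property, so $\Supp Q$ is finite over $R$. The two sequences give $H^0(Q\otimes\N^\vee)\cong H^2(\V\otimes\N^\vee)$, and likewise for the summand $\O$ of $\N$. So $Q$ has finite length $h^2(\V)$, and $h^2(\V\otimes\N^\vee)=r\,h^2(\V)$. By \ref{count}, $Q=0$.

Since $G$ has projective dimension two and affine support, $\V$ is locally free and $\Ext^{\geq3}(G,-)=0$. The approximation property gives $\Ext^{>0}(\N,\V)=0$. Then $\Ext^i(\V,\N\oplus\V)=\Ext^{i+2}(G,\N\oplus\V)=0$ for $i>0$. So $T=\N\oplus\V$ has no higher self-extensions.

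For a coherent sheaf $\G$, let $\mathcal K$ be the cone of $T\Lo_{\End T}\RHom(T,\G)\to\G$. It is bounded above with coherent cohomology, and $\RHom(T,\mathcal K)=0$. Hence $\RHom(G,\mathcal K)=0$, so $\mathcal K$ vanishes at each chosen point $y$. The support of its cohomology sheaves $\mathcal H^j$ therefore contains no compact divisor, and $H^2$ vanishes on them. The hypercohomology spectral sequence now gives $\RG(\mathcal H^j\otimes\N^\vee)=0$, so $\mathcal K=0$ by \ref{euler}. Thus $T$ generates.
\end{proof}

\begin{cor}\label{MMAmodel}
There is a modifying generator $M$ such that $\End_R(M)$ is an MMA, $\N$ is a tilting bundle on $X_M$, and $X_M$ is rigid-free.
\end{cor}
\begin{proof}
The Picard numbers of crepant models are bounded, as the class group of $R$ is finitely generated and there are finitely many crepant divisors. Choose $M_0$ with $X_{M_0}$ of maximal Picard number. If $M_0$ is a summand of a modifying module $M$, then $X_M$ dominates $X_{M_0}$, so they are equal. By \ref{blowup} the number of non-isomorphic indecomposable summands of $M$ is at most the rank of $K_0(\per X_{M_0})$, which is finite. So some such $M$ is maximal. By \ref{IW} and maximality, the tilting bundle of \ref{blowup} lies in $\add\N$. Then $X_M$ is rigid-free by \ref{IW} and \ref{Qfact}.
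\end{proof}

\subsection{Extending a modifying module to a rigid-free model}

\begin{thm}\label{extension}
Let $f\colon X\to\Spec R$ be rigid-free, and let $M$ be a modifying generator. Then there is a vector bundle $N$ on $X$ with $\RHom_X(N,N)=\End_R(M)$.
\end{thm}
\begin{proof}
Let $r$ be the rank of $M$, let $\Lambda=\End_R(M)$, and let $E$ be the union of the compact divisors. Put $N_0=(f^*M)^{\vee\vee}$. A \emph{lattice} is a reflexive subsheaf of $N_0(*E)$ which equals $N_0$ off $E$. Fix a general very ample divisor $H$. It is a surface with Du Val singularities, and its intersection form on compact curves is negative definite. For a lattice $N$, let $c(N)$ be the compactly supported $\QQ$-divisor on $H$ numerically equivalent to $c_1(N)|_H$. Let $b(N)$ be the coefficient of $n$ in the Hilbert polynomial $\chi(([N]-[N_0])(nH))$ of the compactly supported class $[N]-[N_0]$. Define
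\[
\Delta(N)=c(N)^2-2r\,b(N).
\]

\emph{Step 1: $\Delta$ attains a minimum.} Its denominators are bounded, so it suffices to bound it below. Let $\pi\colon\widetilde H\to H$ be the minimal resolution. For sheaves $F,F_0$ on $H$ or $\widetilde H$ which agree off the closed fibre, put
\[
b(F,F_0)=\chi([F]-[F_0])+\tfrac12K\cdot(c_1(F)-c_1(F_0)).
\]
Since $K_H=H|_H$, we have $b(N)=b(N|_H,N_0|_H)$. Let $F=(\pi^*N)^{\vee\vee}$ and $F_0=(\pi^*N_0)^{\vee\vee}$. Then $R^1\pi_*F=0$, and $\pi_*F$ contains the torsion-free sheaf $N|_H$ with finite colength. So $b(F,F_0)\geq b(N)-\mathrm{const}$, where constants are independent of $N$. Also $c(F)^2\leq c(N)^2$, since $c(F)-\pi^*c(N)$ is $\pi$-exceptional.

A fixed full flag in the generic fibre filters $F$ by rank one sheaves, each of finite colength in a line bundle $L_i$. Riemann--Roch gives $b(F,F_0)\leq\frac12\sum c(L_i)^2+\mathrm{const}$. Hence
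\[
\Delta(N)+\mathrm{const}\geq\Big(\sum c(L_i)\Big)^2-r\sum c(L_i)^2=-\sum_{i<j}(c(L_i)-c(L_j))^2\geq0.
\]
From now on let $N$ minimize $\Delta$.

\emph{Step 2: every map $a\colon N\to N(*E)/N$, defined off a finite set, is zero.} Otherwise its image is pure of dimension two, with divisorial cycle $D\neq0$. Let $N_1$ and $N_2$ be the reflexive hulls of the kernel of $a$ and of the preimage in $N(*E)$ of its image. Then $c(N_1)=c(N)-D|_H$, $c(N_2)=c(N)+D|_H$ and $b(N_1)+b(N_2)\geq2b(N)$. So
\[
\Delta(N_1)+\Delta(N_2)\leq2\Delta(N)+2(D|_H)^2<2\Delta(N),
\]
contradicting minimality.

\emph{Step 3: cohomology.} Put $\B=\sEnd N$. Elements of $\Lambda$ are endomorphisms of $N$ with poles along $E$, so $H^0(\B)=\Lambda$ by Step 2. By duality, the Matlis dual of $H^2(N\otimes N^\vee)$ is $\Hom(N\otimes N^\vee,\O(*E)/\O)$. Off the finite set where $N^\vee$ is not CM, we have $\sHom(N^\vee,\O(*E)/\O)=N(*E)/N$. So Step 2 gives $H^2(N\otimes N^\vee)=0$. Let $J\subset\B$ be the image of $N\otimes N^\vee$. Then $H^2(J)=0$, and $H^2(\B)=0$ since $\B/J$ has dimension at most one.

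Over a non-maximal prime, $X$ is the minimal resolution and $N$ is a full sheaf in the sense of \cite{AV}. So $H^1(\B)$ has finite length. The complex $\B^D=\mathbf R\sHom(\B,\O)$ has $\B$ in degree $0$ and the finite length sheaf $Q=\sExt^1(\B,\O)$ in degree $1$. As $\Lambda$ is CM and $H^2(\B)=0$, Grothendieck duality gives $H^1(\B^D)=0$. The exact sequence
\[
0\to H^1(\B)\to H^1(\B^D)\to H^0(Q)\to H^2(\B)
\]
shows that $H^1(\B)=0$ and $Q=0$. Thus $\B$ is CM, $\RG(\B)=\Lambda$, and $H^1(\B/J)=0$.

\emph{Step 4: local freeness.} Take $0\to N'\to V\to N\to0$ with $V$ locally free, so that $N'$ is CM. We check that $\sEnd N'$ is CM. The stabilizer $\mathcal S\subset\sEnd V$ of $N'$ is an extension of $\B$ by $\sHom(V,N')$, so it is CM. Its image $\mathcal S'=\mathcal S/\sHom(N,V)$ in the reflexive sheaf $\sEnd N'$ has finite colength. The map $\mathcal S^\vee\to\sHom(N,V)^\vee=\sHom(V,N)$ is onto, since already $(\sEnd V)^\vee$ surjects. Hence $\sExt^1(\sEnd N',\O)=\sExt^1(\mathcal S',\O)=0$, as required.

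The map $\B/J\to\E^0(N,N)=\E^0(N',N')$ is an isomorphism off a finite set, so $H^1(\E^0(N',N'))=0$. By \ref{duality} the object $N'$ is rigid. As $X$ is rigid-free, $N'$ is locally free, and so $N$ has projective dimension at most one. If $N$ were not locally free, $\sExt^1(N,N)$ would be non-zero of finite length. This is impossible since $\B$ is CM.
\end{proof}

\subsection{The criterion}
Let $r(X)$ be the number of compact prime divisors on $X$.

\begin{lemma}\label{rank}
If $X$ is a $\QQ$-factorial crepant model, then the Euler form on perfect complexes with compact support has rank $2r(X)$.
\end{lemma}
\begin{proof}
The classes whose divisorial cycle is zero form a subgroup of corank at most $r(X)$. It is isotropic, by Riemann--Roch on a resolution, because $\mathrm{ch}_0$ and $\mathrm{ch}_1$ vanish on it. This gives the upper bound. For the lower bound, choose $n$ such that each compact divisor $nE_i$ is Cartier, and let $H$ be general and very ample. The classes $[\O_{nE_j\cap H}]$ pair to zero with each other. They pair with the $[\O_{nE_i}]$ by the definite matrix $(-n^2E_i\cdot E_j\cdot H)$.
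\end{proof}

\begin{thm}\label{main}
Assume (LC).\\
(1) $R$ has an NCCR if and only if every $T^1$-minimal model is smooth.\\
(2) Some $\QQ$-factorial terminalization of $\Spec R$ is derived equivalent to an MMA if and only if every $T^1$-minimal model is terminal.\\
(3) In all cases $R$ has MMAs. They are derived equivalent to a $T^1$-minimal model on which $r(X)$ takes its least value among such models.\\
(4) If $T$ is a tilting bundle on a crepant model $X$, then $\End_X(T)$ is an MMA if and only if $X$ is $T^1$-minimal.\\
Without (LC), all four statements hold with rigid-free in place of $T^1$-minimal.
\end{thm}
\begin{proof}
By \ref{rigidfree} it suffices to prove the last sentence. Part (4) follows from \ref{IW} and \ref{Qfact}. Take $M$ as in \ref{MMAmodel} and put $\Lambda=\End_R(M)$. Every MMA is derived equivalent to $\Lambda$, and so to the rigid-free model $X_M$. Let $X$ be any rigid-free model. It is $\QQ$-factorial by \ref{Qfact}. The bundle $N$ of \ref{extension} gives a fully faithful functor $\per\Lambda\to\per X$.

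Perfect complexes with compact support are those with finite-dimensional endomorphism ring, so they are preserved by fully faithful functors. By \ref{rank}, $r(Y)\leq r(X)$ for every $\QQ$-factorial crepant model $Y$ derived equivalent to $\Lambda$. Taking $Y=X_M$ proves (3).

If a terminalization $Y$ is derived equivalent to $\Lambda$, this inequality says that every crepant divisor over the closed point appears on $X$. The other crepant divisors appear because $\Sing X$ is compact. So $X$ is terminal. Conversely, if $X_M$ is terminal, it is a $\QQ$-factorial terminalization derived equivalent to $\Lambda$. This proves (2).

If $X_M$ is smooth then $\Lambda$ is an NCCR. Conversely, if an NCCR exists then $\Lambda$ has finite global dimension. Then $\RHom(N,-)$ is a right adjoint to $\per\Lambda\to\Db(\coh X)$, so there is a semiorthogonal decomposition into $\langle N\rangle$ and $N^\perp$. It is orthogonal, because $\RHom(\G,N)$ is the $R$-dual of $\RHom(N,\G)$. Objects of $N^\perp$ vanish at the generic point, so every line bundle lies in $\langle N\rangle$. Hence $N^\perp=0$, every coherent sheaf is perfect, and $X$ is smooth. This proves (1).
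\end{proof}

\section{Smoothings of cusps}

A crepant resolution $Y$ is \emph{semistable} if $\dv t\subset Y$ is reduced with simple normal crossings.

\begin{thm}\label{cusp}
Suppose that $R/t$ is a cusp singularity and that $R$ has a semistable projective crepant resolution $Y$. For $a\geq2$ put $R_a=R[u]/(u^a-t)$. Then $R_a$ has a semistable projective crepant resolution, but no NCCR.
\end{thm}
\begin{proof}
Let $X=Y\times_{\Spec R}\Spec R_a$. Its singularities are $xy=u^a$ along the double curves of $\dv t\subset Y$, and $xyz=u^a$ at the triple points. These are Gorenstein quotient singularities. By flat base change $R_a$ has rational singularities and $X$ is a crepant model, and $R_a$ satisfies (LC) with respect to $u$. Subdividing each triangle of the dual complex into $a^2$ triangles in the standard way gives a semistable projective crepant resolution of $X$ \cite{KKMS}.

There is at least one double curve, since a cusp has no crepant resolution. All double curves are compact, since a cusp is normal. So $X$ is singular, complete locally $\QQ$-factorial and lci, with compact singular locus. It is a principal divisor in $Y\times\mathbb A^1$, so $T^1_X$ is a quotient of $\O_X$ and is nef. Thus $X$ is a singular $T^1$-minimal model, and \ref{main}(1) applies.
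\end{proof}

\begin{example}\label{example}
Let $R=\CC[[x,y,z,t]]/(xyz+x^4+y^4+z^4-t^4)$, a smoothing of the cusp $T_{4,4,4}$. The blow-up of the origin is crepant, and its exceptional divisor is the union of three planes $xyz=0$ in $\PP^3$. The $t$-chart is
\[
xyz+t(x^4+y^4+z^4-1)=0.
\]
The singular points of the blow-up are twelve nodes in this chart, four on each double line. Away from them $\dv t$ has simple normal crossings. Blowing up the first plane and then the second resolves the nodes, and gives a semistable projective crepant resolution whose compact divisors are blown-up planes. Its double curves are rational. So the subdivision in \ref{cusp} adds only smooth rational surfaces. Hence for every $a\geq2$ the isolated hypersurface singularity
\[
xyz+x^4+y^4+z^4=u^{4a}
\]
has a projective crepant resolution whose exceptional divisors are smooth rational surfaces with normal crossings, and it has no NCCR.
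\end{example}

\end{document}
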